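# Sharp regularity for smooth linearization at hyperbolic fixed points in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every hyperbolic $A\in GL(n,\mathbb R)$ and every modulus of continuity $\omega$, we decide whether all $C^{1,\omega}$ germs with linear part $A$ are $C^1$-linearizable. The answer is one weighted Dini condition, with explicit exponents given by the spectrum and the Jordan blocks. For germs of class $C^r$, $r>2$, we show that $C^1$-linearizability is decided by the 2-jet. Together these results give the critical smoothness for $C^1$ linearization for every hyperbolic linear part. We also prove Sternberg's $C^k$ linearization theorem with any $r>n(k-1)+2$ derivatives, whatever the eigenvalues. For contractions in dimension $n\ge3$, the exact universal threshold is $(n-1)(k-1)+2$.

## 1. Introduction

Let $F$ be a germ of diffeomorphism of $(\mathbb R^n,0)$ with hyperbolic linear part $A$. It is *$C^k$-linearizable* if $F\circ\Psi=\Psi\circ A$ for a germ of $C^k$ diffeomorphism $\Psi$ of $(\mathbb R^n,0)$. One can always normalize $D\Psi(0)=\mathrm{Id}$.

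A *modulus* is a continuous, strictly increasing, concave function $\omega$ with $\omega(0)=0$. We write $F\in C^{1,\omega}$ if $|DF(x)-DF(y)|\le C\omega(|x-y|)$ near $0$. For noninteger $r$, $C^r$ is the Hölder class.

### Known results

* Hartman [Ha] proved that $C^{1,1}$ contractions are $C^1$-linearizable, and gave a quadratic saddle in $\mathbb R^3$ that is not. Lu, Zhang and Zhang [LZZ] treated $C^{1,\alpha}$ contractions with $\alpha$ above a spectral constant.
* Newhouse [Ne] treated $C^{1,\alpha}$ saddles whose stable and unstable spectra each lie in a narrow annulus. See [RS, ZZJ] for $C^{1,1}$ results under band conditions.
* Belitskii [Be1, Be2] stated that $C^{1,1}$ suffices if $|\lambda|\ne|\lambda'\lambda''|$ for all eigenvalues with $|\lambda'|<1<|\lambda''|$. Zhang, Lu and Zhang [ZLZ] point out that his proof assumes that all spectral subspaces are $F$-invariant. They prove the statement for $C^2$ germs.
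* Samovol [Sa] needs only $\lambda\ne\lambda'\lambda''$, but requires a large number of derivatives.
* In the plane, Zhang and Zhang [ZZ] found the sharp Hölder thresholds. Tong and Li [TL] found the sharp condition on $\omega$ for every planar Jordan form. They leave higher dimensions open, and ask in particular how the logarithmic weight depends on the Jordan blocks.
* For $C^k$ linearization, the usual forms of Sternberg's theorem [Ste, Se, BK] need a number of derivatives that grows with the spread of the spectrum. Stowe [Sto] obtained sharp planar results. As we recall it, Belitskii also states a bound of order $pk$, where $p$ is the number of distinct eigenvalue moduli. We have not checked that statement, and we claim no priority for the existence of a bound in terms of $p$ and $k$.

### New results

List the distinct values of $\log|\lambda|$, for $\lambda$ an eigenvalue of $A$, as
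$$\mu_{-p_s}<\dots<\mu_{-1}<0<\mu_1<\dots<\mu_{p_u},\qquad p=p_s+p_u\le n .$$
Let $E_l$ be the spectral subspace of $\mu_l$, and let $\nu_l+1$ be the size of the largest complex Jordan block of $A_l=A|_{E_l}$. Write $E^s$ and $E^u$ for the stable and unstable subspaces.

Call a triple of indices $(a,i,j)$ *critical* if $\mu_i$ lies between $\mu_a$ and $\mu_j$, endpoints included, and
$$\mu_i=\mu_j+\alpha\mu_a\quad\text{for some }\alpha\in[0,1].$$
Its *type* is the pair $(\alpha,\ \nu_i+\nu_j+\alpha\nu_a)$. For example, $(i,i,i)$ is critical of type $(0,2\nu_i)$. Let $(\alpha_*,m_*)$ be the lexicographically largest type.

**Theorem A.** *Let $A$ be hyperbolic and let $\omega$ be a modulus. Every $C^{1,\omega}$ germ with linear part $A$ is $C^1$-linearizable if and only if*
$$\int_0^1\frac{\omega(s)}{s^{1+\alpha_*}}\Big(\log\frac es\Big)^{m_*}ds<\infty. \tag{1.1}$$
*If $\alpha_*=1$, there is a counterexample of class $C^2$ with $D^2F(0)=0$.*

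Here are some special cases.

* Suppose there is one eigenvalue modulus, or one on each side of the unit circle. Then $(\alpha_*,m_*)=(0,2d-2)$, where $d$ is the size of the largest Jordan block.
* For a contraction, $\alpha_*=1-\mu_{-1}/\mu_{-p}$ and $m_*=\nu_{-1}+(1+\alpha_*)\nu_{-p}$. These first two cases contain all the planar criteria of [TL].
* For a saddle in $\mathbb R^3$ with exponents $-a<-b<0<c$, we have $m_*=0$ and
$$\alpha_*=\max\Big\{1-\frac ba,\ \min\Big(\frac{b+c}{a},\frac{a-b}{c}\Big)\Big\}.$$
* Belitskii's condition is equivalent to $\alpha_*<1$. So his $C^{1,1}$ statement holds without any invariance assumption, and it holds in $C^{1,\alpha}$ exactly when $\alpha>\alpha_*$.

**Theorem B.** *A hyperbolic germ $F$ of class $C^r$, $r>2$, is $C^1$-linearizable if and only if there is a bilinear map $Q:E^s\times E^u\to\mathbb R^n$ such that*
$$D^2F(0)(z,v)=Q(Az,Av)-AQ(z,v)\qquad(z\in E^s,\ v\in E^u). \tag{1.2}$$

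The role of these quadratic terms for very smooth systems is due to Samovol. The new point is the smoothness $r>2$, which is optimal by Theorem A. Equation (1.2) is solvable for every left side exactly when there is no resonance $\lambda=\lambda'\lambda''$ with $|\lambda'|<1<|\lambda''|$. Theorems A and B therefore give the following.

**Corollary.** *If $A$ has no such resonance, then all $C^r$ germs with linear part $A$ are $C^1$-linearizable if and only if $r>1+\alpha_*$. If $A$ has such a resonance, there is a quadratic counterexample.*

**Theorem C.** *Let $k\ge1$ be an integer.*

1. *Put $N=p(k-1)+2$, or $N=(p-1)(k-1)+2$ if $A$ is a contraction with $p\ge2$. Let $F\in C^r$ with $r>N$. If the $N$-jet of $F$ is linearizable, in particular if $A$ has no resonance of order at most $N$, then $F$ is $C^k$-linearizable.*
2. *For $n\ge3$ and $r<(n-1)(k-1)+2$, there is a $C^r$ contraction germ of $\mathbb R^n$, with no resonance of any order, that is not $C^k$-linearizable.*

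Thus the universal threshold in Sternberg's theorem is exactly $(n-1)(k-1)+2$ for contractions in dimension $n\ge3$. For all hyperbolic germs it is at most $k-1$ larger. We do not close this gap, treat the endpoint $r=N$ for $k\ge2$, or determine the best modulus of $D\Psi$ in Theorem A.

### Method

We solve $F\circ\Psi=\Psi\circ A$ for $\Psi$, as in the parameterization method [CFL], successively on sums of consecutive spectral subspaces. We never straighten an invariant manifold or foliation, so $F$ keeps its regularity throughout. Each correction vanishes when either extreme variable does, and its derivatives obey bounds that interpolate between these two variables.

Splitting an error into parts summed forward and backward in time goes back to Sternberg, and decompositions along spectral subspaces to Belitskii. Our weights extend those of [RS]. The counterexamples develop the bumps along an orbit of [TL] and the cone-supported maps of [ZZ].

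## 2. Notation and the induction

Write $x=\sum x_l$ with $x_l=\pi_lx\in E_l$. Let $\partial_l$ be the derivative in $x_l$, and put $\langle t\rangle=1+|t|$. Then
$$\|A_l^t\|\asymp\langle t\rangle^{\nu_l}e^{\mu_lt}\qquad(t\in\mathbb Z). \tag{2.1}$$
Choose Euclidean norms on the $E_l$ for which $|Ax_l|/|x_l|$ is uniformly very close to $e^{\mu_l}$. Put $|x|=\max|x_l|$, and let $B_\delta$ be the closed ball of radius $\delta\le1$. For some $c>0$, both $A|_{E^s}$ and $A^{-1}|_{E^u}$ have norm at most $e^{-c}$. Hence, if $x,A^tx\in B_\delta$ and $\tau$ lies between $0$ and $t$,
$$|A^\tau x|\le\delta e^{-c\min(|\tau|,|t-\tau|)}. \tag{2.2}$$

**Lemma 2.1.** *Let $\mathcal S$ be a linear map of a finite-dimensional space with no eigenvalue in the open unit disc. There is $c_1>0$ such that $\liminf_{t\to\infty}|\mathcal S^tU|\ge c_1|U|$ for all $U$.*

*Proof.* On the generalized eigenspace of $\lambda$, the vector $\lambda^{-t}\mathcal S^tU$ is a polynomial in $t$. It is constant or tends to infinity. ∎

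Put $E_0=\{0\}$ and $\mu_0=\nu_0=0$. An *interval* is a set of indices $I=[a,b]$ with $a\le0\le b$, and $E_I=\bigoplus_{l\in I}E_l$. Functions on $E_I$ are extended to larger spaces by the spectral projection. For $I\ne[0,0]$ and $l\in I$, put
$$\theta_l=\frac{\mu_l-\mu_a}{\mu_b-\mu_a},\qquad \xi=|x_a|,\qquad\zeta=|x_b|,\qquad\rho=\min(\xi,\zeta),$$
with the convention that $\xi=1$ if $a=0$ and $\zeta=1$ if $b=0$. We will use that
$$\theta_l\text{ does not increase as }b\text{ increases},\qquad 1-\theta_l\text{ does not increase as }a\text{ decreases}. \tag{2.3}$$
We treat the cases $a<0<b$ and $b=0$. The estimates for $a=0$ follow from those for $b=0$ by reversing the signs of time and of all exponents.

**The $C^1$ induction.** Write $F=A+f$. For each $I\neq[0,0]$ we construct a $C^1$ germ $R_I:E_I\to\mathbb R^n$ that vanishes where $\rho=0$ and has $DR_I(0)=0$. We require that
$$\Psi_I=\mathrm{id}+\sum_{I'\subset I}R_{I'}$$
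satisfy $F\circ\Psi_I=\Psi_I\circ A$ on $E_I$. The largest interval then gives the linearization.

Suppose this is done for the proper subintervals of $I$. On $E_I$ put $\Psi^0=\mathrm{id}+\sum_{I'\subsetneq I}R_{I'}$ and $\Theta=F\circ\Psi^0-\Psi^0\circ A$. The equation for $R=R_I$ is
$$R\circ A-AR=\mathcal N(R):=\Theta+f(\Psi^0+R)-f(\Psi^0). \tag{2.4}$$

If $b=0$, then $Z=\Psi^0-x_a$ is the solution on $E_{[a+1,0]}$. Hence
$$\Theta=f(Z+x_a)-f(Z). \tag{2.5}$$

If $a<0<b$, put
$$X=x_a+\sum_{0\le b'<b}R_{[a,b']},\qquad Y=x_b+\sum_{a<a'\le0}R_{[a',b]},\qquad Z=\Psi^0-X-Y.$$
Then $|X|\le C\xi$ and $|Y|\le C\zeta$. Also $X$ and $Z$ do not depend on $x_b$, and $Y$ and $Z$ do not depend on $x_a$. The maps $Z$, $Z+X$ and $Z+Y$ are the solutions for three subintervals. Therefore
$$\Theta=f(Z+X+Y)-f(Z+X)-f(Z+Y)+f(Z), \tag{2.6}$$
$$\begin{aligned}\partial_l\Theta={}&[Df(\Psi^0)-Df(Z+X)-Df(Z+Y)+Df(Z)]\,\partial_lZ\\&+[Df(\Psi^0)-Df(Z+X)]\,\partial_lX+[Df(\Psi^0)-Df(Z+Y)]\,\partial_lY.\end{aligned} \tag{2.7}$$

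## 3. Sufficiency in Theorem A

Assume (1.1) and write $\alpha=\alpha_*$. Concavity gives $\omega(s)\ge s\,\omega(1)$ on $[0,1]$, so $\alpha<1$. We run the induction with the additional hypothesis
$$|\partial_lR_I|\le Cw_l,\qquad w_l:=\xi^{\alpha\theta_l}\zeta^{\alpha(1-\theta_l)}.$$

### 3.1. Series

Fix $\mu>0$ and $\nu,M,\beta\ge0$, and put $s_t=\langle t\rangle^\nu e^{-\mu t}$. Since $s_{t+1}/s_t\to e^{-\mu}$, comparison on the intervals $[s_{t+1},s_t]$ gives
$$\sum_{t\ge0}\langle t\rangle^Me^{\beta\mu t}\omega(s_t)\asymp\int_0^1\frac{\omega(s)}{s^{1+\beta}}\Big(\log\frac es\Big)^{M+\beta\nu}ds \tag{3.1}$$
for every modulus, with constants independent of the modulus.

Apply this to $\omega(\sigma\,\cdot)$, where $0<\sigma\le1$. For every critical triple $(a,i,j)$ with $a<0$, maximality of $(\alpha_*,m_*)$ gives
$$\sum_{t\ge0}\langle t\rangle^{\nu_i+\nu_j}e^{(\mu_j-\mu_i)t}\,\omega(\sigma\|A_a^t\|)\le C\int_0^1\frac{\omega(\sigma s)}{s^{1+\alpha}}\Big(\log\frac es\Big)^{m_*}ds\le C\sigma^\alpha. \tag{3.2}$$
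For $a>0$ the same holds with the sum over $t\le0$. In particular $\omega(\sigma)\le C\sigma^\alpha$.

From now on $\nu=\max\nu_l$. For a nondecreasing function $m\ge0$, put
$$[m]=\sum_{d\ge0}\langle d\rangle^{2\nu}m(\delta e^{-cd}).$$
Since $(0,2\nu)$ is a type, (3.1) shows that $[\omega]$ is finite. It tends to $0$ with $\delta$.

### 3.2. The kernels

Fix $I=[a,b]$ with $a<0$. Let $\Pi^+$ be the spectral projection of $\mathbb R^n$ onto the $E_i$ with $\mu_i\ge\mu_a+\mu_b$, and let $\Pi^-=\mathrm{Id}-\Pi^+$. Let $i_+$ be the smallest nonzero index in the first group and $i_-$ the largest in the second. If $\Pi^-=0$, put $\mu_{i_-}=\mu_a-1$ and $\nu_{i_-}=0$. Define
$$\Gamma_t=\begin{cases}-A^{-t-1}\Pi^+,&t\ge0,\\ A^{-t-1}\Pi^-,&t<0,\end{cases}\qquad K_l(t)=\langle t\rangle^{\nu_l+\nu_{i_\pm}}e^{(\mu_l-\mu_{i_\pm})t}.$$
Here the sign is $+$ for $t\ge0$ and $-$ for $t<0$, and $l\in I$ may be $0$. We have
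$$\|\Gamma_t\|\le CK_0(t),\qquad K_0(t)\|A_l^t\|\le CK_l(t).$$
Whenever it converges, $R=\sum_t\Gamma_t\,g\circ A^t$ solves $R\circ A-AR=g$.

For a bounded function $\psi$ on $B_\delta\subset E_I$, put
$$(K_l*\psi)(x)=\sum_{t:\,A^tx\in B_\delta}K_l(t)|\psi(A^tx)|,\qquad\|\psi\|_l=\sup_{B_\delta}K_l*\psi .$$
Call $\psi$ *$l$-summable* if this series converges uniformly on $B_\delta$. Constants below do not depend on $\delta$.

**Lemma 3.1.** *Let $[m]<\infty$ and $\tilde\psi(x)=m(|x|)(K_l*\psi)(x)$. Then $K_l*\tilde\psi\le C[m]\,K_l*\psi$. If $\psi$ is $l$-summable, so is $\tilde\psi$.*

*Proof.* We have
$$(K_l*\tilde\psi)(x)=\sum_t|\psi(A^tx)|\sum_\tau K_l(\tau)\,m(|A^\tau x|)\,K_l(t-\tau),$$
where both $A^tx$ and $A^\tau x$ lie in $B_\delta$. Let $d=\min(|\tau|,|t-\tau|)$.

If $\tau$ lies between $0$ and $t$, then by (2.2) the inner term is at most $\langle d\rangle^{2\nu}m(\delta e^{-cd})K_l(t)$. Otherwise it is at most
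$$m(\delta)\langle d\rangle^{4\nu}e^{-(\mu_{i_+}-\mu_{i_-})d}K_l(t).$$
Summing over $\tau$ proves the inequality.

Now consider the terms with $|\tau|>T$. Those with $|t|>T/2$ are bounded by a multiple of the tail of $K_l*\psi$. Those with $|t|\le T/2$ fall under the second estimate, with $d>T/2$. Both contributions tend to zero uniformly. ∎

For $l\in I\setminus\{0\}$, define $\phi_l$ as follows.

* If $b=0$: $\phi_a=\omega(|x|)$, and $\phi_l=\omega(\xi)$ for $l>a$.
* If $b>0$: $\phi_a=\omega(\zeta)$, $\phi_b=\omega(\xi)$, and $\phi_l=w_l$ for $a<l<b$.

In the last case two exponents have the same sign, so $\alpha>0$. Thus every $\phi_l$ is continuous and vanishes at $0$.

**Lemma 3.2.**

1. *$\omega(\rho)+|\partial_l\Theta|\le C\phi_l\le C'w_l$, and $|\Theta|\le C\omega(|x|)\rho$.*
2. *$K_l*\phi_l\le Cw_l$.*
3. *$\sum_tK_l(t)\sup\{\phi_l(A^tx):x,A^tx\in B_\delta\}$ is finite and tends to $0$ with $\delta$.*

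*Proof.* Part 1 is immediate from (2.5)–(2.7) and $\omega(\sigma)\le C\sigma^\alpha$, except for the bound on $\partial_l\Theta$ when $b>0$ and $a<l<b$. In that case the induction hypothesis and (2.3) give $|\partial_lX|\le C\xi^{\alpha\theta_l}$ and $|\partial_lY|\le C\zeta^{\alpha(1-\theta_l)}$. So
$$|\partial_l\Theta|\le C\big(\rho^\alpha+\zeta^\alpha\xi^{\alpha\theta_l}+\xi^\alpha\zeta^{\alpha(1-\theta_l)}\big)\le Cw_l .$$

For parts 2 and 3, put
$$\kappa_l=(1-\theta_l)(\mu_a+\alpha\mu_b)+\theta_l(\mu_b+\alpha\mu_a).$$
This is strictly increasing in $l$, because $\alpha<1$. By (2.1) and part 1, for $A^tx\in B_\delta$,
$$K_l(t)\phi_l(A^tx)\le C\langle t\rangle^Ce^{(\kappa_l-\mu_{i_\pm})t}\,w_l(x). \tag{3.3}$$

Suppose $b=0$. Then $i_+=a$ and $\kappa_l\ge\mu_a>\mu_{i_-}$, so (3.3) is summable over $t<0$. For $t\ge0$ and $l>a$, use (3.2) with the critical triple $(a,a,l)$ and $\sigma=\xi$. For $t\ge0$ and $l=a$, the sum is at most $[\omega]$, and $w_a=1$.

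Suppose $b>0$. The triples $(a,i_+,b)$ and $(b,i_-,a)$ are critical. Maximality of $\alpha$ gives
$$\mu_{i_-}\le\kappa_a<\kappa_b\le\mu_{i_+}.$$
So (3.3) is summable, except possibly for $l=b$, $t\ge0$ and for $l=a$, $t<0$. For these two sums, (3.2) with the same two triples gives the bounds $C\xi^\alpha=Cw_b$ and $C\zeta^\alpha=Cw_a$.

This proves part 2. Setting $\xi=\zeta=1$ in the termwise bounds gives summable majorants independent of $x$. Part 3 follows by dominated convergence. ∎

### 3.3. Solving (2.4)

Take a smooth $\chi:E_I\to[0,1]$ that equals $1$ near $0$, is supported in the interior of $B_\delta$, and has $|D\chi|\le C/\delta$. Define
$$g_0=0,\qquad R_q=\sum_t\Gamma_t\,g_q\circ A^t\ \text{ on }B_\delta,\qquad g_{q+1}=\chi\,\mathcal N(R_q).$$
We claim that there is $C_0$ such that, for small $\delta$ and all $q$:

* $g_q$ is $C^1$ and vanishes where $\rho=0$;
* for $l\ne0$, $\partial_lg_q$ is $l$-summable and $K_l*\partial_lg_q\le2C_0\,K_l*\phi_l$.

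Assume this for $q$. The differentiated series for $R_q$ converges uniformly. So $R_q$ is $C^1$, vanishes where $\rho=0$, and satisfies
$$|\partial_lR_q|\le C\,K_l*\partial_lg_q\le2CC_0\,K_l*\phi_l. \tag{3.4}$$
By Lemma 3.2(3), the right side is at most $1$ for small $\delta$. Hence $|R_q|\le\rho$ and $|\mathcal N(R_q)|\le C\omega(\delta)\rho$.

Write $\partial_lg_{q+1}=h_q+M_q\,\partial_lR_q$, where $M_q=\chi\,Df(\Psi^0+R_q)$ and
$$h_q=\mathcal N(R_q)\,\partial_l\chi+\chi\,\partial_l\Theta+\chi\,[Df(\Psi^0+R_q)-Df(\Psi^0)]\,\partial_l\Psi^0.$$
Concavity gives $\omega(\delta)\rho/\delta\le\omega(\rho)$. So Lemma 3.2(1) gives $|h_q|\le C_0\phi_l$, with a constant independent of $q$ and $\delta$. This defines $C_0$. Also $|M_q|\le C\omega(|x|)$. By Lemmas 3.1 and 3.2(3), $\partial_lg_{q+1}$ is $l$-summable and
$$K_l*\partial_lg_{q+1}\le C_0\,K_l*\phi_l+C[\omega]\,K_l*\partial_lg_q.$$
Taking $\delta$ so small that $C[\omega]\le\frac12$ proves the claim.

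*Convergence of $R_q$.* Integrating along the segment from $0$ to $x$ gives $\|g_1\|_0\le C\sum_{l\ne0}\|\partial_lg_1\|_l<\infty$. Moreover,
$$|g_{q+1}-g_q|\le C\omega(|x|)\,K_0*(g_q-g_{q-1}).$$
For small $\delta$, Lemma 3.1 gives $\|g_{q+1}-g_q\|_0\le\frac12\|g_q-g_{q-1}\|_0$. Thus $R_q$ converges uniformly to some $R$. Consequently $h_q$ and $M_q$ also converge uniformly.

*Convergence of the derivatives.* Write
$$\partial_lg_{q+1}-\partial_lg_{q'+1}=(h_q-h_{q'})+(M_q-M_{q'})\partial_lR_q+M_{q'}(\partial_lR_q-\partial_lR_{q'}),$$
and let $q,q'\to\infty$. The first term tends to $0$ in $\|\cdot\|_l$, by Lemma 3.2(3) and dominated convergence. So does the second, by Lemma 3.1 with $m=\min(C\omega,\sup|M_q-M_{q'}|)$, for which $[m]\to0$. The third has norm at most $\frac12\|\partial_lg_q-\partial_lg_{q'}\|_l$.

The finite number $\limsup\|\partial_lg_q-\partial_lg_{q'}\|_l$ is therefore at most half of itself, so it is zero. Hence $R_q\to R$ in $C^1$, and $R$ solves (2.4) near $0$. By (3.4) and Lemma 3.2(2), $DR(0)=0$ and $|\partial_lR|\le Cw_l$. This completes the induction. ∎

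## 4. Necessity in Theorem A

Suppose (1.1) fails. Choose a critical triple $(a,i,j)$ of type $(\alpha_*,m_*)$, taking $a=i=j$ if $\alpha_*=0$. Passing to inverse maps preserves the types, the regularity classes and linearizability. So we may assume $a<0$.

### 4.1. The map

Choose nonzero $z\in E_a$, $v\in E_j$ and $\ell\in E_i^*$. For $t\ge0$ put
$$z_t=A^tz,\qquad v_t=A^tv,\qquad\ell_t=\ell\circ A^{-t},\qquad\gamma_t=|\ell_{t+1}||v_t|.$$

* If $\alpha_*<1$, choose them with maximal growth: $|z_t|\asymp\|A_a^t\|$, $|v_t|\asymp\|A_j^t\|$ and $|\ell_t|\asymp\|A_i^{-t}\|$. By (3.1), $\sum\gamma_t\,\omega(|z_t|)=\infty$.
* If $\alpha_*=1$, choose real parts of eigenvectors. The three sequences then grow purely exponentially, and $\gamma_t|z_t|\asymp1$.

Given numbers $0\le c_t\le C\gamma_t\omega(|z_t|)$, choose maps $M_t:E_j\to E_i$ of rank at most one with $\|M_t\|=c_t/\gamma_t$ and $\ell_{t+1}M_tv_t=c_t$. Put $\tilde M_t=A^{-t-1}M_tA^t$, so that $\ell\tilde M_tv=c_t$.

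Fix $\eta\in(0,\frac14)$ so small that the balls $\{|x-z_t|\le2\eta|z_t|\}$ are disjoint. Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ near $0$ and supported in $B_\eta$. With $\pi$ the projection onto $E_a+E_j$, define
$$F(x)=Ax+\sum_{t\ge0}\chi\Big(\frac{\pi x-z_t}{|z_t|}\Big)\,M_t\,\pi_j(x-z_t).$$
The summands have disjoint supports. The $t$-th has first derivative $O(\|M_t\|)$ and second derivative $O(\|M_t\|/|z_t|)$. By concavity, its derivative has modulus $C\omega$, uniformly in $t$. Thus $F\in C^{1,\omega}$ and $DF(0)=A$.

We now choose the $c_t$ so that no $C^1$ germ $\Phi$ satisfies $\Phi\circ F=A\Phi$, $\Phi(0)=0$ and $D\Phi(0)=\mathrm{Id}$. Write $\Phi_i=\pi_i\Phi$.

### 4.2. The case $\alpha_*=0$

Here $\|\tilde M_t\|\le Cc_t$. Fix a small $\varepsilon>0$, and divide the nonnegative integers successively into finite *blocks* alternating with finite *gaps*.

On each block choose $c_t\le\gamma_t\omega(|z_t|)$ with $\sum c_t=\varepsilon$. On each gap put $c_t=0$, and make the gap so long that
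$$\max_{t\in\text{gap}}\|A_i^tUA_i^{-t}\|\ge\tfrac12c_1\|U\|\quad\text{for all }U\in\mathrm{End}(E_i). \tag{4.1}$$
This is possible by Lemma 2.1 and compactness of the unit sphere.

Suppose $\Phi$ exists. We have $F(z_t)=z_{t+1}$. So $H_t=\partial_i\Phi_i(z_t)$ tends to $\mathrm{Id}$ and satisfies $H_{t+1}(A_i+M_t)=A_iH_t$ for large $t$. Then $S_t=A_i^{-t}H_tA_i^t$ satisfies
$$S_{t+1}(\mathrm{Id}+\tilde M_t)=S_t.$$
Thus $S_t$ is constant on each gap, and by (4.1) these constants tend to $\mathrm{Id}$. It follows that the ordered product $\Pi$ of the factors $\mathrm{Id}+\tilde M_t$ over a block tends to $\mathrm{Id}$. But $\ell(\Pi-\mathrm{Id})v\ge\varepsilon-C\varepsilon^2\ge\varepsilon/2$ for every block, a contradiction.

### 4.3. The case $\alpha_*>0$

Now $a\le i<j$. If $\alpha_*<1$, put $c_t=\min(1,\gamma_t\omega(|z_t|))$. If $\alpha_*=1$, put $c_t=1/(t+1)$. In the latter case $\|M_t\|/|z_t|\to0$, so $F\in C^2$ and $D^2F(0)=0$.

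In both cases $\sum c_t=\infty$ and $\|\tilde M_t\|\le C\langle t\rangle^C$. Also $F=A$ on $\{x_j=0\}$, on $\{x_a=0\}$, and on the forward invariant cone $\mathcal C=\{|x_a|<|x_j|\}$.

Suppose $\Phi$ is a conjugacy on a neighbourhood of $B_\delta$. Shifting the time index, we may assume $|z|<\delta/2$. For small $s>0$ we claim that
$$F^t(z+sv)=A^t(z+sv+y_t),\qquad y_t=s\sum_{0\le\tau<t}\chi_\tau\tilde M_\tau v\in E_i, \tag{4.2}$$
where the $\chi_\tau\in[0,1]$ are values of the cutoff.

For $t=O(\log(1/s))$ this follows by induction. Indeed, (4.2) gives $|y_t|\le s\log^C(1/s)$. The $E_a$-component of the orbit equals $z_t$ if $i\ne a$. If $i=a$, then $\alpha_*<1$, and by maximal growth that component is $z_t+O(|y_t||z_t|)$. In either case only the $t$-th bump can act.

As soon as $s|v_t|>2|z_t|$, the orbit lies in $\mathcal C$. This happens by a time $O(\log(1/s))$, and from then on $y_t$ has a constant value $y=y(s)$. For fixed $\tau$ we have $\chi_\tau=1$ when $s$ is small. Hence
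$$\ell y/s=\sum\chi_\tau c_\tau\longrightarrow\infty\qquad(s\to0^+). \tag{4.3}$$
We contradict this by showing $\ell y=O(s)$.

On $E_i$ we have $F=A$, so $U=\partial_i\Phi_i$ satisfies $U(Ax)=A_iU(x)A_i^{-1}$ there. Apply Lemma 2.1 to $U-\mathrm{Id}$ along the forward or backward orbit tending to $0$. It gives $U=\mathrm{Id}$. Thus $\Phi_i$ is the identity on $E_i\cap B_\delta$.

**Suppose $j<0$.** Then $i=a$, since otherwise $(a,a,j)$ would have a larger type. The preceding argument gives $\partial_a\Phi_a=\mathrm{Id}$ on $\mathcal C\cap(E_a\oplus E_j)\cap B_\delta$. So $\Phi_a(x_a+x_j)=x_a+\Phi_a(x_j)$ there. Apply this to (4.2) for large $t$, and use the conjugacy equation. We get $\Phi_a(z+sv)=z+y+\Phi_a(sv)$. Since $\Phi_a(z)=z$, this gives $y=O(s)$.

**Suppose $j>0$.** Then $a<i$. Let $T$ be the last time with $s|v_T|\le\delta/2$. For small $s$ we have $y_T=y$.

The $F$-orbits $A^t(z+sv+y_t)$ and $A^t(sv+y)$ remain in $B_\delta$ for $0\le t\le T$. This is because $\mu_i<\mu_j$, $se^{\mu_jT}\le C$ and $|y_t|\le s\log^C(1/s)$. At time $T$ the two orbits differ by $z_T$. Hence
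$$|\ell\Phi_i(z+sv)-\ell\Phi_i(sv+y)|\le C|\ell_T||z_T|\le Cs\,|\ell_T||z_T||v_T|\le Cs.$$
For the last step, the product of the three norms decays exponentially if $\alpha_*<1$, and is bounded if $\alpha_*=1$.

Next, $\Phi_i(z)=A_i^{-t}\Phi_i(z_t)\to0$ as $t\to\infty$, because $\mu_a<\mu_i$. So $\Phi_i(z+sv)=O(s)$. Finally, $\Phi_i(sv+y)=y+O(s)$. Thus $\ell y=O(s)$.

Both cases contradict (4.3). Theorem A is proved. ∎

## 5. A correction lemma

Fix $k\ge1$ and an interval $I\ne[0,0]$. For $\gamma=(\gamma_l)_{l\in I\setminus\{0\}}$ with $|\gamma|\le k$, let $\partial^\gamma$ be the derivative of order $\gamma_l$ in each block $x_l$. Put
$$\sigma_\gamma=k-\sum\gamma_l(1-\theta_l),\qquad\sigma'_\gamma=k-\sum\gamma_l\theta_l,\qquad W_\gamma=\xi^{\sigma_\gamma}\zeta^{\sigma'_\gamma}.$$
Both exponents are nonnegative. Let $J_I$ be the class of $C^k$ germs $g$ on $E_I$ such that, for some $\beta>0$,
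$$|\partial^\gamma g|\le CW_\gamma|x|^\beta\qquad(|\gamma|\le k). \tag{5.1}$$

**Lemma 5.1.** *Let $V$ be finite-dimensional. Let $G=L+\phi$ be a $C^{k+1}$ germ on $V$, with $L$ linear and invertible, $\phi(0)=0$ and $D\phi(0)=0$. Let $P:E_I\to V$ be a $C^k$ germ with $P(0)=0$ and $\Theta:=G\circ P-P\circ A\in J_I$. Then $G\circ(P+R)=(P+R)\circ A$ for some $R\in J_I$.*

*If $b=0$ and all eigenvalues of $L$ have modulus at least $e^{\mu_a}$, the same holds with $W_\gamma$ replaced by $\tilde W_\gamma$, where $\tilde W_\gamma=\xi$ if $\gamma_a=0$ and $\tilde W_\gamma=1$ otherwise.*

*Proof.* For small $\beta>0$, let $J^\beta$ be the Banach space of $C^k$ maps on $B_1$ normed by the best constant in (5.1). Since $W_{\gamma'}\le W_\gamma\le1$ for $\gamma'\le\gamma$, multiplication by a $C^k$ function $u$ has norm at most $C\|u\|_{C^k}$.

Put $\kappa=k(\mu_a+\mu_b)$. The weights are chosen so that $\sum\gamma_l\mu_l+\sigma_\gamma\mu_a+\sigma'_\gamma\mu_b=\kappa$ for every $\gamma$. So, for $g\in J^\beta$ supported in the interior of $B_1$,
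$$|\partial^\gamma(g\circ A^t)(x)|\le C\langle t\rangle^Ce^{\kappa t}\,W_\gamma(x)\,|A^tx|^\beta\,\|g\|. \tag{5.2}$$

Split $V=V_>\oplus V_=\oplus V_<$ by comparing the moduli of the eigenvalues of $L$ with $e^\kappa$. Write $x=x^s+x^u$. Choose $\psi$ smooth on $E_I\setminus\{0\}$ and homogeneous of degree $0$, with $\psi=1$ where $|x^u|\le|x^s|$ and $\psi=0$ where $|x^u|\ge2|x^s|$.

Multiplication by $\psi$ is bounded on $J^\beta$. Indeed, $\psi$ is constant unless $a<0<b$. In that case $|\partial^{\gamma'}\psi|\le C|x|^{-|\gamma'|}$ and $W_{\gamma-\gamma'}\le W_\gamma|x|^{|\gamma'|}$.

Let $\chi$ be a cutoff equal to $1$ near $0$ and supported inside $B_1$. For $g\in J^\beta$ put
$$g_+=\chi(g_>+\psi g_=),\qquad g_-=\chi g-g_+,$$
$$\mathcal Gg=-\sum_{t\ge0}L^{-t-1}g_+\circ A^t+\sum_{t<0}L^{-t-1}g_-\circ A^t .$$
For small $\beta$, (5.2) shows that the $V_>$ and $V_<$ components converge geometrically in $J^\beta$. So does the $V_=$ component, because $|A^tx|\le2e^{-c|t|}|x|$ on the support of its $t$-th term. Thus $\mathcal G$ is bounded on $J^\beta$, and $(\mathcal Gg)\circ A-L\,\mathcal Gg=g$ near $0$.

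Now replace $\phi$, $P$ and $\Theta$ by their rescalings $u\mapsto\delta^{-1}u(\delta\,\cdot)$. As $\delta\to0$, $P$ stays bounded in $C^k(B_1)$, and $D\phi\to0$ in $C^k$ on bounded sets. Also $\|\Theta\|\le C\delta^\beta$, since $W_\gamma$ is homogeneous of degree at least $1-|\gamma|$. We have
$$\phi(P+R)-\phi(P+R')=\Big(\int_0^1D\phi\big(P+R'+s(R-R')\big)\,ds\Big)(R-R').$$
So, for small $\delta$, the map $R\mapsto\mathcal G\big(\Theta+\phi(P+R)-\phi(P)\big)$ is a contraction of the unit ball of $J^\beta$. Its fixed point, scaled back, is the required $R$.

For the variant take $\kappa=\mu_a$. Then $V_<=0$ and $\psi=1$, so only $t\ge0$ occurs. For these $t$, (5.2) holds with $\tilde W_\gamma$. The rest is unchanged. ∎

## 6. Proof of Theorem B

We may assume $r=2+\epsilon$ with $0<\epsilon<1$. The exponent $\beta>0$ may decrease from line to line.

### 6.1. Sufficiency

Conjugating by $x\mapsto x+Q(x^s,x^u)$, we arrange that $D^2f(0)$ vanishes on $E^s\times E^u$. We run the induction of Section 2 with $R_I\in J_I$ and $k=1$. The weights are $\xi\zeta$ for the function and $W_l=\xi^{\theta_l}\zeta^{1-\theta_l}$ for $\partial_l$. By Lemma 5.1 it suffices to show $\Theta\in J_I$.

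If $b=0$, then (2.5) gives $|\Theta|\le C\xi|x|$ and $|\partial_a\Theta|\le C|x|$. For $a<l<0$ it gives $|\partial_l\Theta|\le C\xi\le CW_l|x|^{1-\theta_l}$.

Let $a<0<b$. By induction, $X=x_a+O(\xi|x|^\beta)$ and $Y=x_b+O(\zeta|x|^\beta)$. The maps $\partial_aX$ and $\partial_bY$ differ from the inclusions by $O(|x|^\beta)$. Therefore
$$\Theta=\int_0^1\!\!\int_0^1D^2f(Z+sX+s'Y)(X,Y)\,ds\,ds'=O(\xi\zeta|x|^\beta),$$
$$\partial_b\Theta=\int_0^1D^2f(Z+sX+Y)(X,\partial_bY)\,ds=O(\xi|x|^\beta).$$
Symmetrically, $\partial_a\Theta=O(\zeta|x|^\beta)$. For $a<l<b$ we have $0<\theta_l<1$, and (2.3) and (2.7) give
$$|\partial_l\Theta|\le C\big(\rho|x|^\epsilon+\zeta\xi^{\theta_l}+\xi\zeta^{1-\theta_l}\big)\le CW_l|x|^\beta .$$
Thus $\Theta\in J_I$.

### 6.2. Necessity

Let $\Psi$ be a normalized $C^1$ conjugacy. After rescaling, it is one on a neighbourhood of $B_1$. Fix $a<0<b$, and let $H$ be the restriction of $D^2f(0)$ to $E_a\times E_b$.

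On bilinear maps $E_a\times E_b\to E_i$, define $\mathcal SQ=A^{-1}Q(A\,\cdot,A\,\cdot)$. We must show that $H_i=A^{-1}\pi_iH$ lies in the image of $\mathcal S-1$. This is automatic unless $\mu_i=\mu_a+\mu_b$, which we now assume.

*Step 1: $\Psi(z)=z+O(|z|^{1+\beta})$ on $E_a$, and likewise on $E_b$.*

The function $U=\partial_a(\Psi-\mathrm{id})$ on $E_a$ tends to $0$ at $0$ and satisfies
$$U(Az)=AU(z)A_a^{-1}+O(|z|).$$
For the components in $E_l$ with $l<a$, forward iteration shows that $U(A^tz)$ decays exponentially, uniformly in $z\in B_1$. For the other components, summing the recurrence from $+\infty$ gives a solution with uniform exponential decay. By Lemma 2.1 it is the only solution tending to $0$. Hence $U(z)=O(|z|^\beta)$. On $E_b$, reverse time.

*Step 2: the mixed difference.*

For $x=z+v\in E_a\oplus E_b$, put $D(z,v)=\Psi(z+v)-\Psi(z)-\Psi(v)$. Then $|D|\le C\min(|z|,|v|)$. By Step 1,
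$$D(Az,Av)-AD(z,v)=H(z,v)+O(|z||v||x|^\beta)+O(|x||D|). \tag{6.1}$$
In particular the right side is $O(|z||v|)$.

Fix $T$, and use the notation $z_t,v_t,\ell_t$ of Section 4. Normalize $|z|=|v_T|=1$. For $0\le t\le T$ put $D_t=D(z_t,v_t)$ and $d=\min(t,T-t)$. At $t=0$ and $t=T$ we have $|D_t|\le C|z_t||v_t|$.

Iterate the $E_l$-component of (6.1). Start from $0$ if $\mu_l<\mu_a+\mu_b$, from $T$ if $\mu_l>\mu_a+\mu_b$, and from the nearer endpoint in case of equality. With (2.1) this gives $|D_t|\le C\langle d\rangle^C|z_t||v_t|$. Substituting into (6.1) and using (2.2), we obtain, for some $c'>0$,
$$D_{t+1}-AD_t=H(z_t,v_t)+O(e^{-c'd}|z_t||v_t|).$$

For $\ell\in E_i^*$ put $n_t=|\ell_t||z_t||v_t|$. Then $n_t\le C\langle d\rangle^C(n_0+n_T)$. Apply $\ell_{t+1}\pi_i$ to the last equation and sum over $t$. With $S_T=\sum_{0\le t<T}\mathcal S^tH_i$, this gives
$$|\ell S_T(z,v)|\le C\big(|\ell||z||v|+|\ell_T||z_T||v_T|\big), \tag{6.2}$$
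where $C$ does not depend on $T$. By homogeneity, (6.2) holds for all $\ell,z,v$.

*Step 3: conclusion.*

In each of $E_i^*$, $E_a$ and $E_b$, choose a basis that is orthogonal both for the given norm and for the norm at time $T$. Assign each coefficient of $S_T$ in these bases to the larger of the two terms in (6.2). This writes $S_T=Q_T+Q'_T$, with $\|Q_T\|$ and $\|\mathcal S^{-T}Q'_T\|$ bounded independently of $T$. Modulo the image of $\mathcal S-1$,
$$T\,H_i\equiv S_T\equiv Q_T+\mathcal S^{-T}Q'_T .$$
The right side is bounded as $T\to\infty$, so $H_i\equiv0$. ∎

## 7. Proof of Theorem C

For $k=1$, part 1 follows from Theorem B. In §§7.1–7.2 let $k\ge2$. After a polynomial change of coordinates, $f\in C^{N+\epsilon}$ for some $\epsilon\in(0,1)$, and all derivatives of $f$ of order at most $N$ vanish at $0$. For $I=[a,b]$, write $|I|=b-a$ for the number of blocks in $E_I$.

### 7.1. The construction

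**Proposition 7.1.** *Let $I_*$ be an interval with $N=|I_*|(k-1)+2$. There is a $C^k$ germ $\Psi:E_{I_*}\to\mathbb R^n$, tangent to the inclusion at $0$, with $F\circ\Psi=\Psi\circ A$.*

*Proof.* Let $T_l$ take the Taylor polynomial of degree less than $k$ in the block $x_l$, at $x_l=0$. Put $\Delta_l=1-T_l$.

For $I\subset I_*$, write points of $E_{I_*}$ as $x+y$, with $x\in E_I$ and $y$ in the remaining blocks. Let $T^I$ be the product of the $T_l$ over those remaining blocks. Let $V_I$ be the space of $\mathbb R^n$-valued polynomials in $y$ of degree less than $k$ in each block. For $Q\in V_I$ near $0$, define
$$G_I(Q)=\big(T^I[F(y+Q(y))-Ay]\big)\circ A^{-1}.$$
For a map of the form $\Psi(x+y)=y+P(x)(y)$, with $P:E_I\to V_I$, we then have
$$T^I(F\circ\Psi-\Psi\circ A)=0\quad\Longleftrightarrow\quad\mathcal E(P):=G_I\circ P-P\circ A=0. \tag{7.1}$$

Write $G_I=L+\phi$, where $LQ=AQ\circ A^{-1}$. The coefficients of $\phi(Q)$ are sums of products of one derivative of $f$ at $Q(0)$, of order at most $(|I_*|-|I|)(k-1)$, with a polynomial in $Q$. Hence, with $N_I=|I|(k-1)+2$,
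$$\phi\in C^{N_I},\qquad D^q\phi(Q)=O(|Q|^\epsilon)\quad(0\le q\le N_I). \tag{7.2}$$
For $|I|=1,2,3$ we have $N_I=k+1,\ 2k,\ 3k-1$ respectively. For $|I|\ge4$ we have $N_I\ge3k$.

We construct $V_I$-valued germs $R_I\in J_I$ such that $\mathrm{id}+\sum_{I'\subset I}R_{I'}$ satisfies (7.1) for $I$. Here each $R_{I'}$ is viewed as a function on $E_{I_*}$ that is polynomial in the blocks outside $I'$. For $I=[0,0]$ there is nothing to construct, since $T^If=0$. For $I=I_*$ we obtain the proposition, with tangency following from (5.1).

Suppose the proper subintervals of $I$ are done. Put $P=x+\sum_{I'\subsetneq I}R_{I'}$ and $\Theta=\mathcal E(P)$. By Lemma 5.1, it suffices to prove $\Theta\in J_I$.

We use two facts. First, if $\gamma'$ is $\gamma$ with its $l$-th entry set to zero, Taylor's formula gives
$$|\partial^\gamma\Delta_lH|\le C|x_l|^{k-\gamma_l}\sup|\partial_l^k\partial^{\gamma'}H|, \tag{7.3}$$
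where the supremum is over the segment from $0$ to $x_l$ with the other variables fixed. Second, a function that is polynomial in $x_l$ with $C^k$ coefficients may be differentiated any number of times in $x_l$, in addition to $k$ times in the other variables. By (7.2), every chain rule term below contains a factor $O(|x|^\epsilon)$.

**The case $b=0$.** Here $P$ is polynomial of degree less than $k$ in $x_a$, and $T_a\Theta=0$ by induction. So $\Theta=\Delta_a\phi(P)$. Formula (7.3) needs $k$ derivatives of $\phi$ if $|I|=1$, and at most $2k$ otherwise. Thus $\Theta\in C^k$ and
$$|\partial^\gamma\Theta|\le C\xi^{k-\gamma_a}|x|^\epsilon\le CW_\gamma|x|^\epsilon .$$

**The case $a<0<b$.** Now put
$$X=\sum_{0\le b'<b}R_{[a,b']},\qquad Y=\sum_{a<a'\le0}R_{[a',b]},\qquad Z=P-X-Y.$$
Then $X$ and $Z$ are polynomial of degree less than $k$ in $x_b$. Likewise $Y$ and $Z$ are polynomial of degree less than $k$ in $x_a$. By (2.3), for $|\gamma|\le k$ and all $q$,
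$$|\partial_b^q\partial^\gamma X|\le C\xi^{\sigma_\gamma},\qquad|\partial_a^q\partial^\gamma Y|\le C\zeta^{\sigma'_\gamma}. \tag{7.4}$$
The induction hypothesis gives
$$T_b\mathcal E(Z+X)=0,\qquad T_a\mathcal E(Z+Y)=0,\qquad T_aT_b\mathcal E(Z)=0.$$
The linear part of $\mathcal E$ preserves polynomial degrees, and $1-T_aT_b=\Delta_a+\Delta_b-\Delta_a\Delta_b$. Hence $\Theta=\Theta_1+\Theta_2+\Theta_3+\Theta_4$, where
$$\begin{aligned}\Theta_1&=\phi(Z+X+Y)-\phi(Z+X)-\phi(Z+Y)+\phi(Z),\\ \Theta_2&=\Delta_b[\phi(Z+X)-\phi(Z)],\\ \Theta_3&=\Delta_a[\phi(Z+Y)-\phi(Z)],\\ \Theta_4&=\Delta_a\Delta_b\,\phi(Z).\end{aligned}$$
All four terms are $C^k$. Indeed, Taylor coefficients in one block are $C^k$ because $N_I\ge2k-1$. Coefficients in both blocks are constant if $|I|=2$, and are $C^k$ otherwise because $N_I\ge3k-2$.

*The term $\Theta_1$.* Write it as $\iint D^2\phi(Z+sX+s'Y)(X,Y)\,ds\,ds'$. Since $N_I\ge2k\ge k+2$, Leibniz's rule and (7.4) give $\Theta_1\in J_I$.

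*The terms $\Theta_2$ and $\Theta_3$.* Apply (7.3) with $l=b$ to
$$H=\phi(Z+X)-\phi(Z)=\Big(\int_0^1D\phi(Z+sX)\,ds\Big)X.$$
Since $k-\gamma_b\ge\sigma'_\gamma$ and $\sigma_{\gamma'}=\sigma_\gamma$, it suffices to show $|\partial_b^k\partial^{\gamma'}H|\le C\xi^{\sigma_{\gamma'}}|x|^\epsilon$.

If $k+|\gamma'|+1\le N_I$, this follows from the integral expression and (7.4). Otherwise $|I|=2$ and $\gamma_a=k$. Then $\sigma_{\gamma'}=0$, and the bound follows by differentiating the first expression $2k$ times. The term $\Theta_3$ is symmetric.

*The term $\Theta_4$.* Let $g=|\gamma|-\gamma_a-\gamma_b$. If $2k+g\le N_I$, then (7.3) in both blocks gives
$$|\partial^\gamma\Theta_4|\le C\xi^{k-\gamma_a}\zeta^{k-\gamma_b}|x|^\epsilon\le CW_\gamma|x|^\epsilon.$$
The only other possibility is $|I|=3$ and $g=k$, so that $\gamma_a=\gamma_b=0$. In one of the two blocks we then use the weaker bound $|\Delta_lu|\le C|x_l|^{k-1}\sup|\partial_l^{k-1}u|$. This needs $3k-1$ derivatives of $\phi$ and gives
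$$|\partial^\gamma\Theta_4|\le C\min(\xi^{k-1}\zeta^k,\ \xi^k\zeta^{k-1})\,|x|^\epsilon.$$
Here $\sigma_\gamma+\sigma'_\gamma=k$, so one of these two exponents is at most $k/2\le k-1$. The minimum is therefore at most $W_\gamma$.

Thus $\Theta\in J_I$, and the induction is complete. ∎

### 7.2. Proof of part 1

For $N=p(k-1)+2$, apply Proposition 7.1 to the full interval.

Now let $A$ be a contraction with $p\ge2$, let $N=(p-1)(k-1)+2$, and put $a=-p$. The proposition gives a $C^k$ solution $Z$ on $E_{[a+1,0]}$. For $P=Z+x_a$, the error is
$$\Theta=\Big(\int_0^1Df(Z+sx_a)\,ds\Big)x_a.$$
Since $N\ge k+1$, we have $|\partial^\gamma\Theta|\le C\tilde W_\gamma|x|^\epsilon$. The variant in Lemma 5.1, with $G=F$, gives a $C^k$ conjugacy tangent to the identity. ∎

### 7.3. Proof of part 2

Let $k\ge1$ and $q=n-1\ge2$. Use scalar coordinates $x=(x_1,\dots,x_q)=(w,u,v)$, with $w\in\mathbb R^{q-2}$, and one further coordinate $y$. Choose an irrational $\vartheta\in(k-1,k)$ and rates $\tau_1>\dots>\tau_q>0$. Put
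$$\Lambda_l=(k-1)\sum_{l<m\le q-2}\tau_m+\vartheta\tau_{q-1}+k\tau_q\quad(0\le l\le q-2),\qquad\Lambda=\Lambda_0 .$$
Take the ratios $\tau_{l+1}/\tau_l$ so small that
$$\Lambda_{l-1}<k\tau_l\qquad(1\le l\le q-1). \tag{7.5}$$
For a generic such choice, $\tau_1,\dots,\tau_q,\Lambda$ are rationally independent.

Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $|w|$ the Euclidean norm, define
$$\varphi(x)=(w_1\cdots w_{q-2})^{k-1}\,u^\vartheta v^k\,\chi(|w|/u)\,\chi(|v|/u)\quad(u>0),\qquad\varphi(x)=0\quad(u\le0).$$
This function is smooth away from $0$ and positively homogeneous of noninteger degree $r_0=(q-2)(k-1)+k+\vartheta$. So it is $C^{r_0}$. As $\vartheta\to k$, $r_0$ tends to $(n-1)(k-1)+2$, so we can arrange $r_0>r$.

Let $A'=\operatorname{diag}(e^{-\tau_l})$ and
$$F(x,y)=\big(A'x,\ e^{-\Lambda}y+\varphi(x)\big).$$
This is a $C^r$ contraction germ with no resonances. Suppose it is $C^k$-linearizable. The image of $\{y=0\}$ under a normalized conjugacy is the graph of a $C^k$ function $h$. On a small closed cube,
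$$h\circ A'=e^{-\Lambda}h+\varphi .$$

On $\{v>0\}$, the series $h^*=-\sum_{t\ge0}e^{\Lambda(t+1)}\varphi\circ A'^t$ is locally finite and solves the same equation. It vanishes on $\Omega=\{v>2|u|\}$, and every orbit in $\{v>0\}$ eventually stays in $\Omega$. So, on the part of the cube where $v>0$, the function $g_0=h-h^*$ has the following three properties with $l=0$:

* $g_l$ is a $C^k$ function of $x_{l+1},\dots,x_q$;
* $g_l\circ A'=e^{-\Lambda_l}g_l$;
* the derivatives of $g_l$ up to order $k$ are bounded on $\Omega$.

If $g_{l-1}$ has these properties, then by (7.5)
$$\partial_l^kg_{l-1}(x)=e^{(\Lambda_{l-1}-k\tau_l)t}\,(\partial_l^kg_{l-1})(A'^tx)\longrightarrow0.$$
Thus $g_{l-1}$ is a polynomial of degree less than $k$ in $x_l$.

Let $d_l$ be the forward difference in $x_l$ with a fixed small step. For $l\le q-2$, the function $g_l=d_l^{k-1}g_{l-1}$ is a constant multiple of the coefficient of $x_l^{k-1}$. It therefore has the three properties as well. At $l=q-1$ we obtain $d_{q-1}^kg_{q-2}=0$. Hence $\mathcal Dh=\mathcal Dh^*$ for small $v>0$, where
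$$\mathcal Dg(v)=\big(d_1^{k-1}\cdots d_{q-2}^{k-1}\,d_{q-1}^{k}\,g\big)(0,0,v).$$

By the choice of $\Lambda$, the function $e^{\Lambda t}\varphi\circ A'^t$ equals $(w_1\cdots w_{q-2})^{k-1}u^\vartheta v^k$ times two cutoff factors. Put $T(v)=\log(1/v)/(\tau_{q-1}-\tau_q)$, and consider the grid points with $u>0$ used by $\mathcal D$. At these points both cutoffs equal $1$ for $C\le t\le T(v)-C$, and the second vanishes for $t\ge T(v)+C$.

The $k$-th difference of $u^\vartheta$ at $0$ is nonzero, because $\vartheta$ is not an integer. Therefore
$$\mathcal Dh(v)=v^k\big(c_2\log(1/v)+O(1)\big)\qquad(v\to0^+)$$
with $c_2\ne0$. But $\mathcal Dh$ is $C^k$ at $v=0$, and a $C^k$ function that is $o(v^{k-1})$ is $O(v^k)$. This contradiction proves Theorem C. ∎
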